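\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\M}{\mathbf M}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\dist}{\operatorname{dist}}

\title{The failure of multiplicity one for integral cycles in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For generic metrics on manifolds of dimension three to seven, min-max minimal hypersurfaces have multiplicity one. For curves this is known to be false. We prove that, for integral cycles, it is false in every dimension $k\geq1$ and every codimension $c\geq2$. There are open sets of positively curved metrics on $S^{k+c}$ for which a width is carried by a non-degenerate unstable minimal sphere with arbitrarily large multiplicity. In every codimension $c\geq4$, there are also open sets of metrics for which Almgren's original min-max construction gives such a sphere with multiplicity two.
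\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed connected oriented Riemannian manifold of dimension $n$. Min-max methods can be applied to the volume functional, as in the work of F. Almgren and J. Pitts \cite{Alm65,Pitts}, or to a regularization such as the Allen-Cahn functional. In both cases they produce minimal submanifolds with integer multiplicities, so a new critical value may only give a multiple of a solution which is already known.

F. C. Marques and A. Neves \cite{MN} conjectured that, for generic metrics and $3\leq n\leq7$, two-sided unstable min-max minimal hypersurfaces have multiplicity one. O. Chodosh and C. Mantoulidis \cite{CM} proved this for the Allen-Cahn equation when $n=3$, and X. Zhou obtained the following result.

\begin{theorem}\cite{Zhou}
If $3\leq n\leq7$ and $g$ is bumpy, every width of the volume spectrum is the area of an embedded two-sided minimal hypersurface of multiplicity one.
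\end{theorem}

A. Chu and Y. Li \cite{CL} showed further that some optimal sequence of sweepouts detects only hypersurfaces of multiplicity one, both for bumpy metrics and for metrics of positive Ricci curvature. Higher multiplicity does occur in the examples of Z. Wang and X. Zhou \cite{WZ}, but there the hypersurface is degenerate.

Curves behave differently. Y. Liu, F. Pacard and J. Wei \cite{LPW} constructed solutions of the Allen-Cahn equation on surfaces, of bounded Morse index, which converge with multiplicity two to a non-degenerate geodesic. For the widths of a surface, higher multiplicity was found by N. Aiex \cite{Aiex} and, on open sets of metrics, by J. Marx-Kuo, L. Sarnataro and D. Stryker \cite{MSS}. The usual explanation is that two nearby sheets of dimension at least two can be joined by a neck which decreases volume, while two nearby arcs cannot.

Is the failure of generic multiplicity one, then, peculiar to curves? We show that, for integral cycles, it occurs in all dimensions as soon as the codimension is at least two.

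\medskip

Write $n=k+c$, with $k\geq1$ and $c\geq2$. Let $\mathcal Z_k(M)$ be the space of integral $k$-cycles with the flat topology, and let $\M_g$ denote mass. These are the cycles of Almgren's isomorphism theorem \cite{Alm62}. They also arise from phase transitions in codimension two \cite{PPS}.

A continuous map $\Phi:X\to\mathcal Z_k(M)$, defined on a finite complex, has a \emph{degree} on each $c$-cycle of $X$, which counts how many times $M$ is swept out (see Section 2). Modulo $2$, the degree defines a class $\lambda(\Phi)\in H^c(X;\Z_2)$. We consider the widths
\[
\omega_m(g):=\inf\Big\{\sup_X\M_g(\Phi)\ :\ \lambda(\Phi)^m\neq0\Big\}
\]
and
\[
\mathbf W(g):=\inf\Big\{\sup_{S^c}\M_g(\Phi)\ :\ \Phi:(S^c,*)\to(\mathcal Z_k(M),0)\text{ has degree }1\Big\}.
\]
The first is the usual volume spectrum (see \cite{Guth,GT}), with sweepouts made of integral cycles. The second is the width of the homotopy class which corresponds to $[M]$ under Almgren's isomorphism.

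A sequence of competitors $\Phi_i$ is \emph{optimal} if $\sup\M_g(\Phi_i)$ tends to the width. Its \emph{critical set} consists of the subsequential varifold limits of cycles $\Phi_i(p_i)$ whose masses tend to the width. Min-max theory finds its solutions in this set.

\begin{definition}
A width is \emph{carried by} a varifold $V$ if $V$ belongs to the critical set of every optimal sequence, and some optimal sequence has critical set equal to $\{V\}$.
\end{definition}

Our first result concerns metrics close to an elongated ellipsoid. Spaces of metrics have the $\mathcal C^\infty$ topology, and $|\Sigma|_g$ denotes the volume of $\Sigma$.

\begin{theorem}\label{th:A}
Let $k\geq1$, $c\geq2$ and $m_0\geq1$. There is a nonempty open set $\mathcal U$ of metrics of positive sectional curvature on $S^{k+c}$ with the following property. Each $g\in\mathcal U$ has an embedded non-degenerate minimal $k$-sphere $\Sigma_g$, with trivial normal bundle and Morse index $c$, such that for $1\leq m\leq m_0$:
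\begin{enumerate}
\item[(i)] if $m$ is a power of $2$, then $\omega_m(g)=m|\Sigma_g|_g$, and this width is carried by $m\Sigma_g$;
\item[(ii)] if $m$ is not a power of $2$ and $k\geq2$, then $\omega_m(g)<m|\Sigma_g|_g$.
\end{enumerate}
\end{theorem}

The second result shows that higher multiplicity already appears in the most basic construction of the theory.

\begin{theorem}\label{th:B}
Let $k\geq1$ and $c\geq4$. There are a closed oriented manifold $M^{k+c}$ and a nonempty open set $\mathcal U$ of metrics on $M$ with the following property. Each $g\in\mathcal U$ has an embedded non-degenerate minimal $k$-sphere $\Sigma_g$, with trivial normal bundle and Morse index $c-2$, such that
\[
\mathbf W(g)=2|\Sigma_g|_g,
\]
and this width is carried by $2\Sigma_g$.
\end{theorem}

When $c\geq5$, the index counted with multiplicity is $2(c-2)$, which exceeds the number $c$ of parameters. The weighted index bound known for hypersurfaces therefore fails as well. The unweighted bound for mod $2$ widths in arbitrary codimension is due to M. Gaudet and T. Talipov \cite{GT}.

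Generically, no other smooth minimal submanifold has the right volume either.

\begin{corollary}\label{co}
Let $w=m|\Sigma_g|_g$ be one of the widths in Theorem~\ref{th:A}(i) or Theorem~\ref{th:B}. For $g$ in a residual subset of $\mathcal U$, the only finite sum of closed embedded minimal $k$-submanifolds, with positive integer multiplicities and total volume $w$, is $m\Sigma_g$.
\end{corollary}

Two facts are behind these results. Sheets with the same orientation cannot be joined by a neck. In codimension at least two, sheets can also turn around one another, and the topology of the resulting families forces some of them to collide. The powers of $2$, and the Steenrod square in the proof of Theorem~\ref{th:B}, guarantee that the colliding sheets have the same orientation.

The elongated geometry is borrowed from \cite{WZ,MSS}. The lower bounds in those papers use the regularity of min-max hypersurfaces and geodesics, which is not available here. We prove instead a sharp inequality for arbitrary integral currents, Proposition~\ref{pr:mass}. It is a version with multiplicity of B. White's minimax property of non-degenerate minimal submanifolds \cite{Wh94}. Its ingredients are the $BV$ estimate for slices \cite{AK,JS} and Almgren's retraction for $Q$-valued maps \cite{DS}. Families parameterized by symmetric products, and their relation to cup powers and Steenrod squares, go back to \cite{DT} and were used for widths by L. Guth \cite{Guth}.

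\begin{remark}
Orientations are essential: for $k\geq2$, our examples do not disprove multiplicity one for mod $2$ cycles (Remark~\ref{re:mod2}). Nor do they contradict the theorem of A. Pigati and T. Rivi\`ere \cite{PR}, which concerns parameterized surfaces and allows multiple covers. In Corollary~\ref{co}, we do not exclude singular stationary varifolds of mass $w$.
\end{remark}

Section 2 recalls the degree. Section 3 contains the topological part of the proof, and Section 4 the mass inequality. In Section 5 we construct the metrics and compute their widths. Section 6 treats multiplicities which are not powers of $2$, and Section 7 proves Corollary~\ref{co}.

\section{The degree of a family of cycles}

Let $D$ be a Riemannian $n$-manifold which is bi-Lipschitz to an open Euclidean ball. A \emph{cycle in $D$} is an integer rectifiable current of finite mass with no boundary in $D$. By the relative isoperimetric inequality, a cycle $T$ of dimension less than $n$ bounds in $D$ an integer rectifiable current of mass at most $C_D\M(T)$. Let $\Fill(T)$ be the infimum of the masses of such fillings. By the constancy theorem, an $n$-cycle of mass less than the volume of $D$ vanishes.

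Let $\Phi$ be a family of $k$-cycles in $D$, parameterized by a finite complex $X$ and continuous for $\Fill$. We recall the construction of \cite{Alm62}. Subdivide $X$ finely and set $\Psi=\Phi$ on the vertices. For each simplex $\sigma$ of dimension $1\leq j\leq c$, choose inductively a $(k+j)$-current $\Psi(\sigma)$ of small mass with $\partial\Psi(\sigma)=\Psi(\partial\sigma)$. If $z$ is a $c$-cycle of $X$, with coefficients in $\Z$ or $\Z_2$, then $\Psi(z)$ is a multiple of $[\![D]\!]$. This multiple is the degree of $\Phi$ on $z$.

The degree does not depend on the choices. It is natural in $X$, homotopy invariant and additive in $\Phi$. The degree of a family of cycles in $M$ is that of its restriction to any such $D\subset M$. We need the following standard property.

\begin{lemma}\label{le:close}
There is $\varepsilon_0>0$, depending only on $D$, such that two families with $\Fill(\Phi(p)-\Phi'(p))<\varepsilon_0$ for all $p\in X$ have the same degree.
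\end{lemma}

\begin{proof}
Choose $\Psi$ and $\Psi'$ with masses less than $\varepsilon_0$ on simplices of positive dimension. For $\dim\sigma\leq c-1$, the isoperimetric inequality gives inductively currents $H(\sigma)$, of mass at most $C\varepsilon_0$, with
\[
\partial H(\sigma)=\Psi(\sigma)-\Psi'(\sigma)-H(\partial\sigma).
\]
If $\dim\sigma=c$, the right-hand side is an $n$-cycle of mass at most $C\varepsilon_0$. It vanishes if $\varepsilon_0$ is small. Summing over a $c$-cycle proves the lemma.
\end{proof}

\section{Signed configurations of points}

Our manifolds will fiber, with small fibers $N:=S^k$, over a domain in a Riemannian manifold $(P,g_P)$ of dimension $c$. We use two models, each with a smooth function $q\geq0$ and a point $o$.

\medskip\noindent
{\bf Model I} ($c\geq2$). Here $P=\R^c$, $q(x)=|x|^2$ and $o=0$.

\medskip\noindent
{\bf Model II} ($c\geq4$). Here $P=\CP^2\times\R^{c-4}$, with the product of the standard metrics. For $x=([\zeta_0:\zeta_1:\zeta_2],x'')$, set
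\[
t:=\frac{|\zeta_0|^2}{|\zeta|^2},\qquad s:=\frac{|\zeta_2|^2}{|\zeta|^2},\qquad q:=2t+|x''|^2,\qquad o:=([0:1:0],0).
\]

\medskip

In both cases, let $B:=\{q<1\}$ and $W:=\{q=0\}$. Then $\overline B$ is a disc bundle over $W$, which is a point in Model I and a projective line in Model II. On $\overline B$ we have $|\nabla q|\leq C\sqrt q$, and $\sqrt q$ is Lipschitz.

Let $\hat P:=\overline B/\partial B$. In Model I this is $S^c$. In Model II it is the $(c-4)$-fold suspension of $\CP^2$. Its reduced mod $2$ cohomology then has a basis consisting of a class $\alpha$ of degree $c-2$ and of $Sq^2\alpha$.

Let $\mathbb V$ be the space of finite signed measures on $B$, with the norm
\[
\|\nu\|:=\sup\big\{\nu(\varphi)\ :\ \varphi\in\mathcal C^1(\overline B),\ \varphi|_{\partial B}=0,\ |\nabla\varphi|\leq1\big\}.
\]
The map $a\mapsto\delta_a$ is continuous from $\hat P$ to $\mathbb V$, the base point being sent to $0$. We consider the following compact subsets of $\mathbb V$:
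\begin{itemize}
\item $K_m$, the sums of at most $m$ terms $\pm\delta_a$;
\item $\SP^j$, the sums of at most $j$ terms $\delta_a$, which form the $j$-th symmetric product of $\hat P$;
\item $K_m':=\bigcup_{j=1}^{m-1}(\SP^j-\SP^{m-j})$, with $K_1':=\{0\}$;
\item $A_m$, the sums of exactly $m$ terms $\delta_a$ with $a\in W$.
\end{itemize}
Thus $K_m=\SP^m\cup(-\SP^m)\cup K_m'$. To see that these sets are finite polyhedra, embed $\hat P$ semialgebraically in a Euclidean space, with the base point at the origin. The moments of degrees $1,\ldots,2m$ separate the elements of $K_m$ and identify each of these sets with a compact semialgebraic set.

Fix a product of small balls $D\Subset N\times B$. The family $S\mapsto[\![N]\!]\times S$, restricted to $D$, defines a class $\lambda\in H^c(K_m;\Z_2)$. On $\SP^1=\hat P$, this class is the generator. By additivity, its pull-back to $\SP^j\times\SP^{m-j}$ under $(S,S')\mapsto S\pm S'$ is $\lambda_1+\lambda_2$, where the index refers to the factor.

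The configurations of $j$ distinct points of $B$ form a manifold whose complement in $\SP^j$ has codimension at least $c\geq2$. Hence $\SP^j$ has a mod $2$ fundamental class. The next computation is classical.

\begin{lemma}\label{le:top}
In Model I, $\langle\lambda^m,[\SP^m]\rangle=1$.
\end{lemma}

\begin{proof}
For $b\in B$, the set $U_b$ of configurations avoiding $b$ is contractible. So $\lambda$ has a unique lift $\lambda_b\in H^c(\SP^m,U_b)$. Its pull-back to $\hat P^m$ is the sum of the local classes of the point $b$ in the $m$ factors.

If $b_1,\ldots,b_m$ are distinct, the product $\lambda_{b_1}\cdots\lambda_{b_m}$ is a class relative to the complement of the single point $\sum\delta_{b_i}$. Near $(b_1,\ldots,b_m)$, the map $\hat P^m\to\SP^m$ is a homeomorphism, and only the $i$-th summand of $\lambda_{b_i}$ is nonzero. The product is therefore the local orientation class.
\end{proof}

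The main result of this section says that equally oriented points must meet over $W$.

\begin{proposition}\label{pr:top}
Let $f:X\to K_m$ be continuous. Assume one of the following:
\begin{enumerate}
\item[(a)] we are in Model I, $m$ is a power of $2$, and $f^*\lambda^m\neq0$;
\item[(b)] we are in Model II, $m=2$, $X=S^c$, and $f^*\lambda\neq0$.
\end{enumerate}
Then $f(X)$ meets $A_m\cup(-A_m)$.
\end{proposition}

\begin{proof}
Suppose not. By compactness, there is $\varepsilon>0$ such that each element of $f(X)$ made of $m$ points of equal sign has a point in $\{q\geq\varepsilon\}$. Dilating the fibers of $\overline B\to W$ gives a based homotopy of $\hat P$, starting at the identity, which sends $\{q\geq\varepsilon\}$ to the base point. The induced homotopy of $K_m$ preserves $K_m'$ and pushes $f$ into $K_m'$. We may thus assume that $f(X)\subset K_m'$.

\medskip\noindent
{\bf Case (a).} We show that $\lambda^m=0$ on $K_m'$. For $0<j<m$, let $C_j$ be the set of configurations of $m$ distinct points of $B$, of which exactly $j$ are positive. It is open in $K_m'$. It is a manifold of dimension $mc$, and it is connected since $c\geq2$. The complement of $\bigcup C_j$ in $K_m'$ has smaller dimension. A mod $2$ cycle of dimension $mc$ in $K_m'$ is therefore determined by its multiplicities on the sets $C_j$.

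The image of $[\SP^j\times\SP^{m-j}]$ under $(S,S')\mapsto S-S'$ has multiplicity one on $C_j$ and zero on the other sets. These images consequently generate $H_{mc}(K_m';\Z_2)$. Since $m$ is a power of $2$, the pull-back of $\lambda^m$ to $\SP^j\times\SP^{m-j}$ is
\[
(\lambda_1+\lambda_2)^m=\lambda_1^m+\lambda_2^m.
\]
This vanishes, because each factor has dimension less than $mc$. Hence $\lambda^m=0$ on $K_m'$, a contradiction.

\medskip\noindent
{\bf Case (b).} The map $(a,b)\mapsto\delta_a-\delta_b$ identifies $K_2'$ with $(\hat P\times\hat P)/\Delta$, where $\Delta$ is the diagonal. The class $\alpha_1+\alpha_2$ vanishes on $\Delta$, so it comes from a class $\alpha'\in H^{c-2}(K_2';\Z_2)$. Both $Sq^2\alpha'$ and $\lambda$ pull back to $\lambda_1+\lambda_2$ on $\hat P\times\hat P$. This pull-back is injective in degree $c$, since $H^{c-1}(\Delta;\Z_2)=0$. Hence $\lambda=Sq^2\alpha'$ on $K_2'$. As $H^{c-2}(S^c;\Z_2)=0$, we obtain $f^*\lambda=0$, a contradiction.
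\end{proof}

We also need a retraction onto $K_m$ which is Lipschitz near $\pm A_m$. We will use twice the following observation. If $S\in K_m$ and $S(1-\sqrt q)>m-1$, then
\begin{equation}\label{eq:test}
S=\sum_{i=1}^m\delta_{a_i}\qquad\text{and}\qquad\sum_{i=1}^m\sqrt{q(a_i)}=m-S(1-\sqrt q).
\end{equation}
The functional $\nu\mapsto\nu(1-\sqrt q)$ is bounded on $\mathbb V$ and equals $m$ on $A_m$.

\begin{lemma}\label{le:retr}
There are $\varepsilon_1,\Lambda>0$ and a continuous retraction $r$ of the $\varepsilon_1$-neighborhood of $K_m$ in $\mathbb V$ onto $K_m$ such that, whenever $r(\nu)\in A_m\cup(-A_m)$,
\[
\|r(\nu)-S\|\leq\Lambda\|\nu-S\|\qquad\text{for all }S\in K_m.
\]
\end{lemma}

\begin{proof}
Embed $P$ in some $\R^L$. By \eqref{eq:test}, the elements of $K_m$ close to $A_m$ are unordered $m$-tuples of points of $\{q\leq1/4\}$. On such tuples, Kantorovich duality and a cutoff show that $\|\cdot\|$ is equivalent to the matching distance $\min_\sigma\sum|a_i-b_{\sigma(i)}|$.

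The space of unordered $m$-tuples in $\R^L$ is bi-Lipschitz to a Lipschitz retract of a Euclidean space \cite[Section 2]{DS}. Every Lipschitz map into it therefore extends from a subset of a metric space to the whole space. Extend in this way the inclusion of the above tuples to $\mathbb V$, and apply to each point the nearest point projection onto $P$. For some $\varepsilon_2>0$, this gives a Lipschitz map $r:\mathcal N\to K_m$ on the closed $2\varepsilon_2$-neighborhood $\mathcal N$ of $A_m$. It is the identity on $\mathcal N\cap K_m$.

Define $r(\nu):=-r(-\nu)$ on $-\mathcal N$, and let $r$ be the identity on $K_m$. A finite polyhedron is an absolute neighborhood retract, so $r$ extends continuously to a neighborhood of $K_m$. Choose $\varepsilon_1$ so that $\|r(\nu)-\nu\|<\varepsilon_2$ whenever $\dist(\nu,K_m)<\varepsilon_1$.

Suppose $r(\nu)\in A_m$, the other case being symmetric. If $\|\nu-S\|\leq\varepsilon_2$, then $\nu,S\in\mathcal N$, and the inequality follows from the Lipschitz bound. Otherwise, $\|r(\nu)-S\|\leq\varepsilon_2+\|\nu-S\|\leq2\|\nu-S\|$.
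\end{proof}

\section{The mass of centered cycles}

Let $h$ be the unit round metric on $N=S^k$ and let $v$ be its volume. We set
\[
Y:=N\times B,\qquad\Sigma:=N\times\{o\},\qquad g_R:=h+R^2g_P,
\]
where $R\geq1$. Let $\pi:Y\to N$ be the projection and $\Omega:=\pi^*\mathrm{dvol}_h$. For a $g_R$-unit simple $k$-vector $\xi$, define $\theta\in[0,\pi/2]$ by $\cos\theta=|\Omega(\xi)|$. We write $d(x)$ for the distance from $x$ to $o$ in $P$. In this section, constants $C$ depend only on $k$, $m$ and the model.

\begin{definition}
Given a metric $g$ on $Y$, let $\rho\,\mathrm{dvol}_h$ be its volume form on $\Sigma$. We say that $g$ is \emph{$(R,\delta)$-admissible} if $|\rho-1|\leq\delta$ and if, for some $\gamma>0$,
\begin{equation}\label{eq:adm}
|\xi|_g\geq\rho(y)\Big(1-\delta\big(q(x)+\sin^2\theta\big)+\gamma\,d(x)^2\Big)
\end{equation}
for every $g_R$-unit simple $k$-vector $\xi$ at every $(y,x)\in Y$.
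\end{definition}

Let $T$ be a $k$-cycle in $Y$, and let $\mu_T$ be its mass measure for $g_R$. For almost every $y$, its slice by $\pi$ is a finite sum $S_y$ of signed Dirac masses in $B$. We have
\[
\int_N\chi(y)\,S_y(\varphi)\,dy=T(\chi\varphi\,\Omega),\qquad\int_N\M(S_y)\,dy\leq\mu_T(Y).
\]
We define
\[
\nu_T:=\frac1v\int_NS_y\,dy,\qquad u_T(y):=S_y(1-q),\qquad E(T):=\int_Y(q+\sin^2\theta)\,d\mu_T.
\]

\begin{proposition}\label{pr:mass}
Given $m$, there is $R_0$ with the following property. Suppose that $Y\subset M$ and that $g$ is $(R,\delta)$-admissible on $Y$, with $R\geq R_0$ and $\delta\leq\frac1{12(m+1)}$. Let $\Phi:X\to\mathcal Z_k(M)$ be continuous, with $\sup\M_g(\Phi)\leq(m+\frac14)v$.

Then there is a continuous map $f:X\to K_m$ with $f^*\lambda=\lambda(\Phi)$ such that, whenever $f(p)\in\pm A_m$, the cycle $T=\pm\Phi(p)$ satisfies
\begin{equation}\label{eq:main}
\M_g(T)\geq m|\Sigma|_g+\M_g\big(T\llcorner(M\setminus Y)\big)+\frac{E(T)}{16}+\frac\gamma2\int_Yd^2\,d\mu_T
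\end{equation}
and $\int_N|u_T-m|\leq E(T)$.
\end{proposition}

The proof has three steps. We first control the oscillation of the slices. We then replace a family of cycles by a family of configurations. Finally, we prove a quadratic estimate for the cycles which correspond to $A_m$.

\begin{lemma}\label{le:bv}
If $\varphi\in\mathcal C^1(\overline B)$ vanishes on $\partial B$, then $u_\varphi(y):=S_y(\varphi)$ belongs to $BV(N)$, and
\begin{equation}\label{eq:bv}
|Du_\varphi|\leq\frac1R\,\pi_*\big(|\nabla\varphi|\sin\theta\,\mu_T\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:poinc}
\int_N\|S_y-\nu_T\|\,dy\leq\frac CR\int_Y\sin\theta\,d\mu_T.
\end{equation}
\end{lemma}

\begin{proof}
By truncation, we may assume that $\varphi$ has compact support. For a smooth $(k-1)$-form $\beta$ on $N$, the identity $\partial T(\varphi\,\pi^*\beta)=0$ gives
\[
\int_Nu_\varphi\,d\beta=-T(d\varphi\wedge\pi^*\beta).
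\]
The form $d\varphi\wedge\pi^*\beta$ has $g_R$-norm $|\nabla\varphi||\beta|/R$ and vanishes on the tangent $k$-vector of $N$. Its value on $\xi$ is therefore at most $|\nabla\varphi||\beta|\sin\theta/R$. This proves \eqref{eq:bv}.

If $|\nabla\varphi|\leq1$, Green's representation formula on $N$ now gives, for almost every $y$,
\[
|S_y(\varphi)-\nu_T(\varphi)|\leq\frac CR\int_Y\dist_N(y,\pi(\cdot))^{1-k}\sin\theta\,d\mu_T.
\]
The right-hand side does not depend on $\varphi$. Taking the supremum over a countable dense set of $\varphi$, and integrating in $y$, we get \eqref{eq:poinc}.
\end{proof}

From now on we assume that
\begin{equation}\label{eq:bound}
\mu_T(Y)\leq(m+\tfrac12)v.
\end{equation}
Then $\M(S_y)\leq m$ on a set of measure at least $v/(2m+2)$. By \eqref{eq:poinc} and the inequalities of Chebyshev and Cauchy-Schwarz, there is a set $G\subset N$ of measure at least $v/(4m+4)$ such that
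\begin{equation}\label{eq:good}
S_y\in K_m\quad\text{and}\quad\|S_y-\nu_T\|\leq\frac CR\sqrt{E(T)}\leq\frac{C'}R\qquad\text{for }y\in G.
\end{equation}
In particular, $r(\nu_T)$ is defined when $R$ is large.

\begin{lemma}\label{le:coarse}
For $R$ large enough, every $T$ satisfying \eqref{eq:bound} has
\[
\Fill\big(T-[\![N]\!]\times r(\nu_T)\big)<\varepsilon_0
\]
in the fixed domain $(D,g_1)$.
\end{lemma}

\begin{proof}
Let $R_i\to\infty$, and let $T_i$ satisfy \eqref{eq:bound} for $g_{R_i}$. Set $S^i:=r(\nu_{T_i})$ and $Z_i:=T_i-[\![N]\!]\times S^i$. By \eqref{eq:good}, the continuity of $r$ and the compactness of $K_m$, we have $\|\nu_{T_i}-S^i\|\to0$.

It follows from \eqref{eq:poinc} that $Z_i(\varphi\,\Omega)\to0$ for every $\varphi\in\mathcal C_c^\infty(Y)$. A test form which contains a differential coming from $B$ vanishes on $[\![N]\!]\times S^i$ and has $g_{R_i}$-comass $O(1/R_i)$. Hence $Z_i\to0$ weakly in $Y$.

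The $Z_i$ are integer cycles of bounded $g_1$-mass, so they converge to $0$ locally in the flat norm \cite[\S31]{Simon}. Thus $\Fill(Z_i)\to0$ in $D$, which proves the lemma.
\end{proof}

We say that $T$ is \emph{centered} if there is $A\in A_m$ such that $\|A-S\|\leq\Lambda\|\nu_T-S\|$ for all $S\in K_m$.

\begin{lemma}\label{le:fine}
For $R$ large enough, every centered $T$ satisfying \eqref{eq:bound} has
\[
\int_N|u_T-m|\leq\frac CR\,E(T).
\]
\end{lemma}

\begin{proof}
Write $E=E(T)$ and $u=u_T$. For $y\in G$, the centering condition and \eqref{eq:good} give $\|S_y-A\|\leq C\sqrt E/R$. Hence
\[
S_y(1-\sqrt q)\geq m-C\sqrt E/R>m-1.
\]
By \eqref{eq:test}, $S_y=\sum_{i=1}^m\delta_{a_i}$ with $\sum\sqrt{q(a_i)}\leq C\sqrt E/R$. Therefore
\[
|u(y)-m|=\sum_{i=1}^m q(a_i)\leq CE/R^2\qquad\text{for }y\in G.
\]
On the other hand, \eqref{eq:bv} yields
\[
|Du|(N)\leq\frac CR\int_Y\sqrt q\,\sin\theta\,d\mu_T\leq\frac CRE.
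\]
The measure of $G$ is bounded from below, so the Poincar\'e inequality gives
\[
\int_N|u-m|\leq C|Du|(N)+C\int_G|u-m|\leq\frac CRE.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:mass}]
By \eqref{eq:adm}, $|\xi|_g\geq1-3\delta$, so every $\Phi(p)$ satisfies \eqref{eq:bound}. The map $T\mapsto\nu_T$ is Lipschitz from the flat norm to $\mathbb V$. Hence $f(p):=r(\nu_{\Phi(p)})$ is continuous. Lemmas~\ref{le:coarse} and~\ref{le:close} give $f^*\lambda=\lambda(\Phi)$.

If $f(p)\in\pm A_m$, then $T=\pm\Phi(p)$ is centered by Lemma~\ref{le:retr}. Observe that
\[
1-(1-q)\cos\theta\geq\max\big(q,\tfrac12\sin^2\theta\big)\geq\tfrac13(q+\sin^2\theta).
\]
Since $\delta\leq1/12$, it follows from \eqref{eq:adm} that
\[
|\xi|_g\geq\rho\Big((1-q)\cos\theta+\tfrac14(q+\sin^2\theta)+\gamma d^2\Big).
\]
The integral of $\rho(1-q)\cos\theta$ against $\mu_T$ is at least $\int_N\rho\,u_T$. Using $\frac12\leq\rho\leq2$ and $\int_N\rho=|\Sigma|_g$, we obtain
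\[
\M_g(T\llcorner Y)\geq m|\Sigma|_g-2\int_N|u_T-m|+\frac{E(T)}8+\frac\gamma2\int_Yd^2\,d\mu_T.
\]
For $R$ large, Lemma~\ref{le:fine} gives $\int_N|u_T-m|\leq E(T)/32$. This completes the proof.
\end{proof}

\section{Local geometry about the minimal sphere and the computation of the widths}

Fix $R$ and $\delta$ for which Proposition~\ref{pr:mass} applies to all $m\leq m_0$ in Model I, and to $m=2$ in Model II. For a small $\tau>0$, define $F:P\to\R$ by
\[
F:=1-\tau|x|^2\quad\text{(Model I)},\qquad F:=1+\tau(s-t-|x''|^2)-\psi(t)\quad\text{(Model II)}.
\]
Here $\psi$ is smooth and nondecreasing, with $\psi=0$ on $[0,\frac12]$ and $\psi(1)=2$. We set
\[
M:=\{(z,x)\in\R^{k+1}\times P\ :\ |z|^2=F(x)\},
\]
with the metric $g_*$ induced by $|dz|^2+R^2g_P$.

In Model I, $(M,g_*)$ is an ellipsoid. In Model II, the critical points of $F$ are the three coordinate points of $\CP^2\times\{0\}$. The critical values are $1+\tau$, $1$ and $-1-\tau$, and only the first is a local maximum. So $M$ is a closed connected oriented manifold in both cases.

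Let $\Sigma_x$ be the oriented sphere lying over $x$ if $F(x)>0$, and let $\Sigma_x:=0$ otherwise. It depends continuously on $x$, as a cycle and as a varifold. We embed $Y$ in $M$ by $(y,x)\mapsto(\sqrt{F(x)}\,y,x)$. Then $\Sigma=\Sigma_o$ and
\[
g_*=F\,h+R^2g_P+(d\sqrt F)^2\qquad\text{on }Y.
\]
Finally, let $P_-:=P$ in Model I. In Model II, let $P_-:=\ell\times\R^{c-4}$, where $\ell$ is the line $\{\zeta_2=0\}$. On $P_-$, the function $F$ attains its maximum only at $o$, and this maximum is non-degenerate.

\begin{lemma}\label{le:metric}
Fix $\tau$ small enough. For every $g$ in a neighborhood $\mathcal U$ of $g_*$, the following properties hold after pulling back $g$ by a diffeomorphism close to the identity.
\begin{enumerate}
\item The sphere $\Sigma$ is minimal and non-degenerate. Its index is $c$ in Model I and $c-2$ in Model II.
\item The metric $g$ is $(R,\delta)$-admissible on $Y$.
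\item For some $\kappa>0$ and all $x\in P_-$, we have $|\Sigma_x|_g\leq|\Sigma|_g-\kappa\min(d(x)^2,1)$.
\item For all $x\in P$, we have $|\Sigma_x|_g\leq\frac32|\Sigma|_g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first $g_*$. Since $F(o)=1$ and $dF(o)=0$, the sphere $\Sigma$ is minimal. Its Jacobi operator, acting on maps $N\to T_oP$, is
\[
-\Delta_h+\frac k{2R^2}\nabla^2F(o).
\]
The Hessian is non-degenerate and of size $O(\tau)$. It has $c$ negative eigenvalues in Model I and $c-2$ in Model II. This gives (1) for small $\tau$. Properties (3) and (4) follow from $|\Sigma_x|_{g_*}=v\max(F(x),0)^{k/2}$.

In Model II, $s+t+|x''|^2$ is comparable to $d^2$ on $B$, and
\[
s-t-|x''|^2\geq(s+t+|x''|^2)-2q.
\]
In Model I, $d^2=q$. In both cases, for some $\gamma>0$ depending on $\tau$,
\begin{equation}\label{eq:star}
|\xi|_{g_*}\geq F^{k/2}(1-C\tau\sin^2\theta)\geq1-C'\tau(q+\sin^2\theta)+2\gamma d^2.
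\end{equation}
We fix $\tau$ with $C'\tau\leq\delta/2$.

Now let $g$ be close to $g_*$. The implicit function theorem gives a non-degenerate $g$-minimal sphere $\Sigma_g$ close to $\Sigma$, with the same index. Pulling back by a diffeomorphism which tends to the identity as $g\to g_*$, we may assume that $\Sigma_g=\Sigma$. After a further small shear, we may also assume that the directions of $P$ are $g$-orthogonal to $\Sigma$ along $\Sigma$.

Consider the function $J_g(\xi):=|\xi|_g/\rho(y)$ on the bundle of $g_R$-unit simple $k$-vectors over $\overline Y$. It equals $1$ on the submanifold of $k$-vectors tangent to $\Sigma$. Its differential vanishes there as well: in the directions which move $x$ by minimality, and in those which tilt $\xi$ by orthogonality. Since $J_g\to J_{g_*}$ in $\mathcal C^2$, Taylor's formula gives
\[
|J_g-J_{g_*}|\leq o(1)\,(d^2+\sin^2\theta)\qquad\text{as }g\to g_*.
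\]
Together with \eqref{eq:star}, this proves (2).

The function $x\mapsto|\Sigma_x|_g$ is critical at $o$ by minimality. Near $o$, it is $\mathcal C^2$-close to the same function for $g_*$. Elsewhere it is uniformly close to it. This proves (3) and (4).
\end{proof}

In Model I, we shrink $\mathcal U$ so that its metrics have positive sectional curvature. We now construct optimal sweepouts.

\begin{lemma}\label{le:upper}
Let $g\in\mathcal U$. There is a competitor for $\omega_m$ in Model I, and for $\mathbf W$ in Model II with $m=2$, which is continuous as a family of varifolds and whose maximal mass is $m|\Sigma|_g$. This mass is attained only by the cycle $m[\![\Sigma]\!]$.
\end{lemma}

\begin{proof}
In Model I, identify $\hat P$ with $\{F\geq0\}/\{F=0\}$ by a radial homeomorphism which is the identity over the projection of $D$. On $\SP^m$, set
\[
\Phi\Big(\sum\delta_{a_i}\Big):=\sum\Sigma_{a_i}.
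\]
Then $\lambda(\Phi)^m\neq0$ by Lemma~\ref{le:top}. The statement about masses follows from Lemma~\ref{le:metric}(3).

In Model II, let $p_0:=[1:0:0]\in\ell$, and note that $\Sigma_{(p_0,x'')}=0$ for all $x''$. Unordered pairs of points of $\ell$ are the zero sets of binary quadratic forms. They form a projective plane, in which the pairs containing $p_0$ form a line. There is therefore a homeomorphism $\jmath$ from $\CP^2$ onto the space of these pairs such that $\jmath(a)=\{a,p_0\}$ for $a\in\ell$.

Let $e:D^4\to\CP^2$ be a characteristic map for the cell $\CP^2\setminus\ell$. Write $S^4$ as the union of two copies $D^4_\pm$ of $D^4$, and set
\[
\Phi(w,x''):=\begin{cases}\Sigma_{(e(w),x'')}&\text{if }w\in D^4_+,\\[1mm]\Sigma_{(a,x'')}+\Sigma_{(b,x'')},\ \text{ where }\{a,b\}=\jmath(e(w)),&\text{if }w\in D^4_-.\end{cases}
\]
The two formulas agree on the equator. The cycle $\Phi(w,x'')$ vanishes for large $|x''|$, and also when $w$ is a point of the equator lying over $p_0$. So $\Phi$ defines a based map on $S^4\wedge S^{c-4}=S^c$.

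We compute the degree in a ball of $Y$ which does not meet the fibers over $P_-$. Only the first formula contributes there, and it gives each fiber exactly once. The degree is thus $1$ for a suitable orientation of $S^c$.

By Lemma~\ref{le:metric}(4), the first formula gives masses at most $\frac32|\Sigma|_g$. By Lemma~\ref{le:metric}(3), the second gives masses at most $2|\Sigma|_g$, with equality only for $2[\![\Sigma]\!]$.

In both models the spheres are added with the same orientation. There is no cancellation, so the families are continuous as varifolds.
\end{proof}

These families also have no concentration of mass. Imposing this condition or varifold continuity on the competitors, as is customary, therefore does not affect Theorem~\ref{th:A}(i) or Theorem~\ref{th:B}.

\begin{proof}[Proof of Theorem~\ref{th:A}(i) and Theorem~\ref{th:B}]
Let $g\in\mathcal U$ and let $\Phi$ be a competitor. We have $m|\Sigma|_g<(m+\frac14)v$. If $\sup\M_g(\Phi)\leq(m+\frac14)v$, Propositions~\ref{pr:mass} and~\ref{pr:top} give a cycle $T=\pm\Phi(p)$ which satisfies \eqref{eq:main}. So $\sup\M_g(\Phi)\geq m|\Sigma|_g$ in all cases.

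By Lemma~\ref{le:upper}, the width equals $m|\Sigma|_g$. The constant sequence given by that lemma has critical set $\{m\Sigma\}$.

Now let $\Phi_i$ be any optimal sequence. For large $i$, choose $T_i=\pm\Phi_i(p_i)$ as above. By \eqref{eq:main}, $\M_g(T_i)\to m|\Sigma|_g$, while $E(T_i)$, $\int d^2\,d\mu_{T_i}$ and the mass of $T_i$ outside $Y$ all tend to $0$. Any subsequential varifold limit $V$ is thus concentrated on the tangent planes of $\Sigma$.

Moreover, $u_{T_i}\to m$ in $L^1(N)$. For every continuous function $\chi\geq0$ on $N$, we get
\[
\int_Y\chi\circ\pi\,d\mu_{T_i}\geq\int_N\chi\,u_{T_i}\longrightarrow m\int_N\chi.
\]
Hence $V\geq m\Sigma$. The two varifolds have the same mass, so $V=m\Sigma$.
\end{proof}

\section{Cancellation between oppositely oriented sheets}

It remains to prove the second part of Theorem~\ref{th:A}. The argument is a form of the usual neck construction, and it rests on the fact that points have zero capacity when $k\geq2$.

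\begin{proof}[Proof of Theorem~\ref{th:A}(ii)]
Let $g\in\mathcal U$, in Model I. Let $Q$ be the second variation of volume at $\Sigma$, viewed as a continuous quadratic form on $H^1(N;\R^c)$. By Lemma~\ref{le:metric}(3), it is negative definite on constant maps.

Since $k\geq2$, there are smooth functions $\eta:N\to[0,1]$ which vanish on some ball $N_0$ and are arbitrarily close to $1$ in $H^1$. We choose one such that, for some $\kappa'>0$,
\[
Q\big((1-b+b\eta)\,x\big)\leq-\kappa'|x|^2\qquad\text{for all }b\in[0,1]\text{ and }x\in\R^c.
\]
Let $\chi:\R^c\to[0,1]$ be a cutoff, equal to $1$ for $|x|\leq r_0$ and to $0$ for $|x|\geq2r_0$. For $|x|\leq2r_0$, let $\Sigma_x'$ be the graph in $Y$ of
\[
y\mapsto\big(1-\chi(x)+\chi(x)\eta(y)\big)\,x.
\]
Otherwise, set $\Sigma'_x:=\Sigma_x$. This family is homotopic to the family $\Sigma_x$. If $r_0$ is small, Taylor's formula shows that it still satisfies Lemma~\ref{le:metric}(3), with a smaller $\kappa$.

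Since $m$ is not a power of $2$, some binomial coefficient $\binom mj$ with $0<j<m$ is odd. On $\SP^j\times\SP^{m-j}$, consider the family
\[
\Phi:=\sum_{i=1}^j\Sigma'_{a_i}-\sum_{i=j+1}^m\Sigma'_{a_i}.
\]
By Lemma~\ref{le:top}, the class $\lambda(\Phi)^m=(\lambda_1+\lambda_2)^m$ takes the value $\binom mj=1$ on the fundamental class. So $\Phi$ is a competitor for $\omega_m$.

If some $|a_i|\geq r_0$, then $\M_g(\Phi)\leq m|\Sigma|_g-\kappa r_0^2$. Otherwise, all $m$ sheets contain $N_0\times\{o\}$. At least two of them cancel there, and $\M_g(\Phi)\leq m|\Sigma|_g-2|N_0\times\{o\}|_g$. Hence $\omega_m(g)<m|\Sigma|_g$.
\end{proof}

\begin{remark}\label{re:mod2}
Modulo $2$, two coinciding sheets cancel whatever their orientations. The family $\sum\Sigma'_{a_i}$ on $\SP^m$ therefore shows that, for $k\geq2$ and $m\geq2$, the $m$-th width for mod $2$ cycles is strictly less than $m|\Sigma|_g$.
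\end{remark}

\section{Generic metrics}

We use White's theorem \cite{Wh91,Wh17}, which holds in any codimension: for a residual set of smooth metrics, all closed embedded minimal submanifolds are non-degenerate. The remaining step is the standard argument separating volumes by conformal perturbations.

\begin{proof}[Proof of Corollary~\ref{co}]
Consider the pairs $(g,\Gamma)$, where $\Gamma$ is a closed connected embedded non-degenerate minimal $k$-submanifold for $g$. They form a second countable space. By the implicit function theorem, this space is covered by the graphs of countably many continuous maps $g\mapsto\Gamma_i(g)$, each defined on an open set of metrics.

Fix finitely many of these maps and positive integers $n_i$. Let $\mathcal O\subset\mathcal U$ be the open set on which the maps are defined and the signed measure
\[
\sigma_g:=\sum n_i\,\mathcal H^k_g\llcorner\Gamma_i(g)-m\,\mathcal H^k_g\llcorner\Sigma_g
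\]
is nonzero. The function $g\mapsto\sigma_g(M)$ is continuous on $\mathcal O$. By minimality, its derivative at $b=0$ along the path $e^{2b\varphi}g$ is $k\int\varphi\,d\sigma_g$. This is nonzero for a suitable smooth $\varphi$. The zero set of the function in $\mathcal O$ is therefore nowhere dense.

Remove from $\mathcal U$ these countably many nowhere dense sets, together with the metrics excluded by White's theorem. For the remaining metrics, the equality $\sum n_i|\Gamma_i|_g=m|\Sigma_g|_g$ implies $\sigma_g=0$, that is, $\sum n_i\Gamma_i=m\Sigma_g$.
\end{proof}

\end{document}
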